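# A local index theorem for projective varieties with arbitrary singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a complex projective variety with an ambient Kähler metric, we show that the heat supertrace of the minimal $L^2$-Dolbeault complex converges, as a measure, when time goes to zero. No assumption is made on the singularities. The limit is given by a closed Todd current that is locally determined by the metric and extends the Todd form of the regular part. If the singularities are rational then this current represents the Todd class of Baum-Fulton-MacPherson.

## 1. Introduction

Singer [Sin, §4] proposed extending index theory to singular varieties. For the Dolbeault operator, much is known at the global level. Baum, Fulton and MacPherson [BFM] attached a homology Todd class $\operatorname{td}(\mathcal S)$ to each coherent sheaf $\mathcal S$. Pardon and Stern [PS] computed the $L^2$-index. For isolated singularities, Lott [Lo] and Bei-Piazza [BP] identified the K-homology class of the operator.

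On a smooth Kähler manifold there is a finer statement, Patodi's local index theorem [Pat]. It says that the pointwise supertrace of the heat kernel converges to the Todd form. In this paper we prove a local index theorem for all projective varieties. This addresses two questions in [Lo]. The first, at the end of Section 4 there, asks for a Chern-Weil theory that accounts for the $L^2$-index. The second, at the end of Section 5, concerns nonisolated singularities.

Let $X\subset\mathbb P^N$ be a reduced projective variety of pure dimension $n$, with $0<n<N$. Let $\omega$ be a Kähler form on $X_{reg}$ that, near each point of $X$, is the restriction of a Kähler form on an open subset of $\mathbb P^N$. The Fubini-Study form is an example. Let $V$ be a holomorphic vector bundle on $X$, with a Hermitian metric that is smooth in the same sense. Let $\bar\partial_{V,s}$ be the minimal closure of $\bar\partial$ on $V$-valued $(0,*)$-forms on $X_{reg}$, and let $\triangle_V$ be its Laplacian. Define a measure on $X_{reg}$ by

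$$\mu^V_t=\sum_{q=0}^n(-1)^q\operatorname{tr}e^{-t\triangle_V^{0,q}}(x,x)\,d\mathrm{vol}(x).\tag{1.1}$$

Already for a curve, the limit of $\mu_t^V$ cannot be the usual integrand. If $X$ is an irreducible curve of geometric genus $g$, whose singular branches have multiplicities $m_b$, then for $V=\mathcal O_X$ the total mass is

$$1-g=\tfrac12\int_{X_{reg}}c_1(TX_{reg},\omega)-\tfrac12\sum_b(m_b-1).$$

So mass must move to the singular set. If that set has dimension $k>0$ then it is not even clear that $\mu_t^V$ stays bounded. It takes about $t^{-k}$ balls of radius $\sqrt t$ to cover it, and the usual heat expansion is valid in none of them.

**Theorem 1.2.** *There is a closed current $\mathbf{Td}(X)$ of order zero, supported on $X$ and with components of bidimension $(p,p)$, that has the following properties.*

1. *For every $V$, the measures $\mu_t^V$, $0<t\le1$, have uniformly bounded total variation, and for all $f\in C(X)$,*
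$$\lim_{t\to0}\int_Xf\,d\mu^V_t=\big\langle\mathbf{Td}(X),\,f\operatorname{ch}(V)\big\rangle .$$
*Here $\operatorname{ch}(V)$ is the Chern character form.*
2. *The restriction of $\mathbf{Td}(X)$ to an open subset of $X$ depends only on that subset and its metric. On $X_{reg}$ it is the Todd form of $\omega$.*
3. *There are finitely many disjoint smooth locally closed subvarieties $S\subset X_{sing}$, and integrable forms $\beta_S$ on them, such that*
$$\mathbf{Td}(X)=\operatorname{Td}(TX_{reg},\omega)\wedge[X]+\sum_S\beta_S\wedge[S].$$

**Theorem 1.3.** *If $\pi:\widetilde X\to X$ is a resolution then the homology class of $\mathbf{Td}(X)$ is $\pi_*(\operatorname{Td}(T\widetilde X)\cap[\widetilde X])$. In particular, it is $\operatorname{td}(\mathcal O_X)$ when $X$ has rational singularities.*

The Grothendieck group of coherent sheaves is generated by the direct images of structure sheaves of resolutions of subvarieties. Hence for any $X$ and $\mathcal S$, the class $\operatorname{td}(\mathcal S)$ is represented by an integer combination of point masses and the currents $\mathbf{Td}(Z)$, $Z\subset X$.

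The proof does not construct the heat kernel. The cancellation in (1.1) comes from vector fields that are tangent to $X$, almost constant and almost holomorphic. We construct such fields, with errors measured by the Poincaré metric on the space of rescaled translates of $X$. That metric has finite volume, which bounds $\mu_t^V$. For convergence, we compare $\mu_t^V$ with a heat supertrace at a fixed time on a degenerating family of varieties.

Earlier heat equation results assume a metric of conical type. They include the work of Cheeger [Ch], of Brüning-Lesch [BL] on algebraic curves, and of Albin and Gell-Redman [AG] on iterated wedge metrics with an invertibility hypothesis. The metric of a projective variety is generally not of this type. Along the way we prove that $\triangle_V$ has compact resolvent. This is in [OR] for isolated singularities and in [Be1] for surfaces; see also [Be2]. Lärkäng and Wulcan [LW] constructed Chern currents of coherent sheaves on manifolds by a different method, using locally free resolutions.

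Section 2 describes the domain of the operator. Section 3 constructs the vector fields. Section 4 derives the cancellation and a variation formula. Section 5 treats degenerations. In Section 6 we construct the limiting current, and in Section 7 we prove Theorems 1.2 and 1.3.

We write $A\lesssim B$ for $A\le CB$ with a uniform constant, and $A\approx B$ if also $B\lesssim A$.

## 2. Domain and compact resolvent

In this section we identify the domain of the Dolbeault operator with a space of vector-valued forms of top holomorphic degree, and we derive uniform eigenvalue bounds. Until Section 7 we use the maximal complex of $(m,*)$-forms, which is dual to the minimal complex of $(0,*)$-forms.

A *local model* consists of:

- a bounded convex domain $\Omega\subset\mathbb C^M$;
- a Kähler metric $g$ near $\overline\Omega$;
- a union $Y$ of irreducible components of $Z\cap\Omega$, where $Z$ is algebraic of pure dimension $m$, $0<m<M$.

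Constants may depend on $M$, on $\deg Z$ and on $C^1$-bounds for $g$ and $g^{-1}$. Fix a holomorphic function $f$ with $|f|<1/2$ that vanishes on $Y_{sing}$ but on no component of $Y$. Put $Y^\circ=Y-f^{-1}(0)$ and $\ell=-\log|f|^2$.

We use two facts from [De].

- An equation $\bar\partial u=v$ between $L^2$-forms on a manifold extends across a proper analytic subset.
- On a Stein manifold with any Kähler form $\omega$, and a weight $e^{-\varphi}$ with $i\partial\bar\partial\varphi\ge\delta^{-2}\omega$, a closed $(m,q)$-form $v$ with $q>0$ equals $\bar\partial u$ with $\|u\|\le\delta\|v\|$.

Let $Q$ be the maximal $\bar\partial$-operator on $L^2$-forms of type $(m,*)$ on $Y_{reg}$, or equivalently on $Y^\circ$. Put $D=Q+Q^*$ and $H=D^2$. We use the same notation when $Y$ is projective.

Raising indices, an $(m,q)$-form is a section of the holomorphic bundle $K_Y\otimes\Lambda^qTY$. Let $\bar\nabla$ be the Cauchy-Riemann operator of this bundle, and let $\iota(\cdot)$ be contraction with a $(1,0)$-form. For a smooth ambient function $h$, we have $[Q,h]=\bar\partial h\wedge$ and $[Q^*,h]=-\iota(\partial h)$. Ambient forms act by

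$$c(h\,d\bar z^I\wedge dz_{j_1}\wedge\dots\wedge dz_{j_p})=(-1)^p\,h\,d\bar z^I\wedge\iota(dz_{j_1})\cdots\iota(dz_{j_p}).$$

**Lemma 2.1.** *Let $g'$ be a Kähler metric on $Y^\circ$. Let $D_\eta$ be the closure of $\bar\partial+\bar\partial^*$ on $C_c^\infty(Y^\circ)$ for the metric $g+\eta g'$. If $u_\eta$ is bounded in the graph norm of $D_\eta$ as $\eta\to0$, then a subsequence converges in $L^2_{loc}(Y^\circ)$ to an element of $\operatorname{Dom}(D)$. The same holds if $Y$ is projective and $Y^\circ$ is a dense Zariski open subset of $Y_{reg}$.*

*Proof.* Ellipticity gives a local limit $u$, and $u,\bar\partial u\in L^2$ by lower semicontinuity. The Hodge duals of the $u_\eta$ are $(*,0)$-forms in the minimal domain of $\partial$. The $L^2$-norm of a $(*,0)$-form increases with the metric, so these duals are bounded in the minimal domain of $\partial$ for $g$. Their weak limit lies in that domain, which means that $u\in\operatorname{Dom}(Q^*)$. ∎

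**Lemma 2.2.** *On $\operatorname{Dom}(D)$ we have $\|\bar\nabla u\|\le\|Du\|$. An $L^2$-form $u$ with compact support in $Y$ lies in $\operatorname{Dom}(D)$ if and only if*

$$\bar\nabla u\in L^2\quad\text{and}\quad\lim_{k\to\infty}k^{-2}\int_{\ell<k}|\iota(\partial\ell)u|^2=0.\tag{2.3}$$

*In that case $\|\bar\nabla u\|=\|Du\|$.*

*Proof.* Take $g'$ complete. For $v\in C_c^\infty(Y^\circ)$, put $u_\eta=(D_\eta+i)^{-1}v$. The Bochner-Kodaira formula has no curvature term in bidegree $(m,*)$, so $\|\bar\nabla u_\eta\|_\eta^2+\|u_\eta\|_\eta^2=\|v\|_\eta^2$. By Lemma 2.1, $u_\eta$ converges locally to $u=(D+i)^{-1}v$. Hence $\|\bar\nabla u\|^2+\|u\|^2\le\|v\|^2=\|Du\|^2+\|u\|^2$. Such $u$ form a core, so the inequality follows.

Now let $u$ have compact support, with $\bar\nabla u\in L^2$. Put $\theta(s)=(2-s)_+^3$ and $I_k=k^{-2}\int\theta''(\ell/k)|\iota(\partial\ell)u|^2$. The second condition in (2.3) is equivalent to $I_k\to0$. As $\ell$ is pluriharmonic, the weighted Bochner-Kodaira formula [Siu] reads

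$$\int\theta(\ell/k)\big(|\bar\partial u|^2+|\bar\partial^*u|^2-|\bar\nabla u|^2\big)+I_k=\frac2k\operatorname{Re}\int\theta'(\ell/k)\langle\bar\partial^*u,\iota(\partial\ell)u\rangle .$$

The right-hand side is $\lesssim I_k^{1/2}(\int\theta(\ell/k)|\bar\partial^*u|^2)^{1/2}$.

Suppose that $I_k\to0$. Then $\bar\partial^*u\in L^2$ and the two norms are equal. Also $\theta(\ell/k)u/8\to u$ in the graph norm of $\bar\partial^*$, so $u\in\operatorname{Dom}(D)$.

Conversely, suppose that $u\in\operatorname{Dom}(D)$. Then $I_k$ is bounded. So $k^{-1}\theta'(\ell/k)\iota(\partial\ell)u$ is bounded in $L^2$ and tends to zero pointwise, hence weakly. We obtain $8(\|Du\|^2-\|\bar\nabla u\|^2)+\lim I_k=0$, and both terms are nonnegative. ∎

Let $\mathcal A_k(Z)$ be the space of holomorphic $m$-forms on $Z_{reg}$ that are square integrable for the weight $(1+|z|^2)^{-k}$. Project $Z$ generically onto a hypersurface $\{F=0\}\subset\mathbb C^{m+1}$. Square integrable holomorphic forms are sections of the dualizing sheaf, so adjunction gives

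$$\mathcal A_k(Z)\subset\{P\,dz_1\cdots dz_m/\partial_{m+1}F:\ \deg P\le k+\deg Z\}.\tag{2.4}$$

**Lemma 2.5.** *(a) If $u$ is a holomorphic $m$-form of norm one on $Z_{reg}\cap B(x,3\delta)$, then there is $u'\in\mathcal A_k(Z)$ with $\|u-u'\|^2\lesssim(2/5)^k$ on $B(x,\delta)$. The norm of $u'$ is bounded in terms of $x,\delta,k$.*

*(b) Suppose that $\Omega$ meets $n_\Omega$ unit lattice cubes. Let $\mathcal V$ be the closure, in the graph norm of $Q$, of the $(m,0)$-forms in $\operatorname{Dom}(Q)$ with compact support in $Y$. Then the singular values $s_i$ of the inclusion $\mathcal V\to L^2$ satisfy $\sum s_i^{2M+2}\lesssim n_\Omega$.*

*Proof.* For (a), cut $u$ off between the radii $2\delta$ and $3\delta$. Correct it by solving $\bar\partial$ with $\varphi=k\log(1+|z-x|^2/\delta^2)$ and the Kähler form $i\partial\bar\partial\varphi$. The weight is at most $5^{-k}$ where the cutoff varies, and at least $2^{-k}$ on $B(x,\delta)$.

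For (b), a partition of unity reduces us to forms $u$ supported in a unit ball. Extend them by zero to $Z$. On each ball of radius $3\delta$, the form $u$ is within $O(\delta\|\bar\partial u\|)$ of a holomorphic form. Apply (a) with $k\approx\log(1/\delta)$ and use (2.4). Then $u$ is within $O(\delta\|u\|_{\mathcal V})$ of a fixed space of dimension $\lesssim\delta^{-2M-1}$. ∎

By Lemma 2.2, the components in $\Lambda\mathbb C^M$ of a compactly supported element of $\operatorname{Dom}(D)$ lie in $\mathcal V$. Hence if $Y$ is projective then $D$ has compact resolvent, and its eigenvalues have a uniform polynomial lower bound.

We will also need a quantitative form of Weil's double complex. Let $Y$ be projective. Cover the ambient space by coordinate balls $U_i$ of radius $\delta$ with bounded overlap, and take a partition of unity with $|d\rho_i|\lesssim1/\delta$. Consider the Čech-Dolbeault complex of $L^2$-forms of type $(m,*)$, with total differential $\mathbf d=\check\delta\pm Q$. Multiply the norm in Čech degree $p$ by $\delta^{-p}$, and regard global forms as $0$-cochains. Then

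$$\mathbf r(u)=\sum\rho_{i_0}\bar\partial\rho_{i_1}\wedge\dots\wedge\bar\partial\rho_{i_p}\wedge u_{i_0\dots i_p}$$

is a uniformly bounded chain map that is the identity on global forms.

Let $h$ be the minimal solution operator for $\pm Q$ on the intersections of the $U_i$. We have $\|h\|\lesssim\delta$ and $\|\check\delta\|\lesssim1/\delta$. Put $\mathbf h=h\sum_j(-\check\delta h)^j$, a finite sum. Then $\mathbf p=1-\mathbf d\mathbf h-\mathbf h\mathbf d$ equals $\sum_j(-\check\delta h)^j$ followed by the Bergman projection. It is a uniformly bounded chain projection onto the holomorphic cochains. On global forms, $W_\delta=\mathbf r\mathbf p$ and $k_\delta=\mathbf r\mathbf h$ satisfy

$$1-W_\delta=Qk_\delta+k_\delta Q,\qquad\|W_\delta\|\lesssim1,\qquad\|k_\delta\|\lesssim\delta.\tag{2.6}$$

## 3. Lifting vector fields

In this section we show that in an algebraic family, a base vector of bounded Kobayashi length lifts to a vector field with bounded $\bar\partial$-derivative. For points moving in $\mathbb C$, this is the infinitesimal form of the extension theorem for holomorphic motions [BR]. The induction on dimension is modeled on the Lipschitz stratifications of Mostowski [Mo] and Parusiński [Par].

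A *family of dimension* $j<N$ is an algebraic set $\mathcal S\subset\mathbb C^L\times\mathbb C^N$ whose components have dimension $L+j$ and dominate $\mathbb C^L$. It is empty if $j=-1$. Given a holomorphic map $b$ from the unit ball $\mathbb B\subset\mathbb C^k$ to $\mathbb C^L$, put $S=\{(y,z):(b(y),z)\in\mathcal S\}$. We write $\langle s\rangle=1+|\log|s||$.

**Proposition 3.1.** *Let $\mathcal S$ be a family, let $f$ be a polynomial that vanishes on none of its components, and let $R_0>0$. There is a polynomial $\Delta\ne0$ on $\mathbb C^L$ with the following property. For each holomorphic $b:\mathbb B\to\{\Delta\neq0\}$ and each unit vector $v\in\mathbb C^k$, there is a vector field $(v,a)$ tangent to $S\cap\{|y|<\frac12,|z|<R_0\}$ with*

$$|a|+|\bar\partial a|\lesssim1,\qquad|(v,a)\log f|\lesssim\langle f\rangle .$$

*It is defined and smooth off an analytic subset that is nowhere dense in each fiber. The constants do not depend on $b$ or $v$.*

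Say that a $(1,0)$-vector $\delta$ is *tame* for a finite set $\mathcal F$ of functions if they are holomorphic and nonzero at its base point, and

$$|\delta\log(f_1/f_2)|\lesssim\langle f_1/f_2\rangle\qquad\text{for }f_1,f_2\in\mathcal F\cup\{1\}.$$

We recall Landau's theorem: if a holomorphic function $h$ on the unit disk omits $0$ and $1$, then $|h'(0)/h(0)|\lesssim\langle h(0)\rangle$.

**Lemma 3.2.** *Let $\mathcal F$ consist of the branches of finitely many nonzero algebraic functions on an affine space. There is a finite set $\mathcal F'$ of nonzero polynomials such that a vector that is tame for $\mathcal F'$ is tame for $\mathcal F$.*

*Proof.* Choose a Zariski open set $U$ over which the branches are unramified, finite and nonzero, and the nonconstant quotients $f_1/f_2$ omit $1$. Take a compactification of $U$ with simple normal crossing boundary. Choose finitely many unit polydisks, whose coordinates $w_i$ are rational functions and in which the boundary lies in $\{\prod w_i=0\}$, so that the half-size polydisks cover.

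Let $\mathcal F'$ consist of the numerators and denominators of the $w_i$, and a polynomial that vanishes off $U$. If $\delta$ is tame for $\mathcal F'$ then $|\delta\log w_i|\lesssim\log(1/|w_i|)$. So for a fixed $c>0$, the disk $s\mapsto(w_i\exp(cs\,\delta\log w_i))_i$ lies in $U$. Apply Landau's theorem. ∎

Fix $b$ and $v$. A *moving ball* is a tuple $(y,z,r;\xi,\lambda)$, with $0<r\le1$, $\xi\in\mathbb C^N$ and $\lambda\in\mathbb C$. It defines a vector field

$$\delta=db(v)+(\xi+\lambda(z'-z))\cdot\partial_{z'}+\lambda\rho\,\partial_\rho$$

at the points $(b(y),z',\rho)$ of $\mathbb C^L\times\mathbb C^N\times\mathbb C$. For a polynomial $P$, let $\|P\|$ be its supremum over those points with $|z'-z|\le r$ and $|\rho|\le r$. The ball is *tame* for a finite set $\mathcal P\ni1$ of polynomials if their norms are nonzero and there are numbers $\kappa_P$ with

$$\|\delta P-\kappa_PP\|\lesssim\|P\|,\qquad|\kappa_P-\kappa_{P'}|\lesssim\big\langle\|P\|/\|P'\|\big\rangle .$$

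We use three properties.

**(T1)** Tameness is a convex condition on $(\xi,\lambda)$. It persists if we move $z$ by $O(r)$ without changing $\delta$, change $r$ by a bounded factor, change $\xi$ by $O(r)$, or change $\lambda$ by $O(1)$. This is because all norms on polynomials of bounded degree are equivalent.

**(T2)** Suppose that $(db(v),\xi)$ is tangent to a submanifold that submerses to $\mathbb C^L$. Consider those functions $c_\gamma=r^{|\gamma|}\partial^\gamma P(b,z,0)/\gamma!$, $P\in\mathcal P$, that do not vanish identically on it, where $\partial^\gamma$ acts in $(z,\rho)$. If the vector $(db(v),\xi,\lambda r)$ is tame for them, then the ball is tame for $\mathcal P$. Indeed, the rescaled Taylor coefficients of $\delta P$ are the derivatives of the $c_\gamma$. We take $\kappa_P$ to be the logarithmic derivative of the largest $c_\gamma$, and use that $s\langle s\rangle$ is bounded on $(0,1]$.

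**(T3)** If the ball is tame for the set $\mathcal F'$ of Lemma 3.2, then $\delta$ is tame for $\mathcal F$ along $C\times\{\rho\}$, for some $\rho\in[r/2,r]$ and some circle $C$ with center $z$ in a complex line. The radius of $C$ can be taken in $[cr/2,cr]$ for any fixed small $c$. To see this, choose a line through $z$, and $\rho$, such that the product of the members of $\mathcal F'$ is somewhere comparable to the product of their norms. Then choose a circle that stays away from its roots. On that circle $|P|\approx\|P\|$ for all $P\in\mathcal F'$.

**Lemma 3.3.** *Given $j$ and a degree bound, there are $c>0$ and a finite set $\Pi$ of orthogonal projections $\mathbb C^N\to\mathbb C^j$, which can be chosen generically, with the following property. Let $Z$ have pure dimension $j$ and satisfy the degree bound. For $p\in Z$ and $r>0$, some $\pi\in\Pi$ maps a neighborhood of $p$ in $Z\cap B(p,r)$ properly onto $B(\pi p,cr)$.*

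*Proof.* We may assume that $j>0$, $p=0$ and $r=1$. The kernels that meet a given $Z$ at infinity lie in a hypersurface of bounded degree in the Grassmannian. Choose $\Pi$ to lie in no such hypersurface.

Any sequence of varieties $Z_\nu\ni0$ has a subsequence converging locally to another such variety $Z$. Choose $\pi\in\Pi$ that is finite on $Z$, and small balls $B'\subset\mathbb C^j$ and $B''\subset\ker\pi$ such that $Z$ misses $\overline{B'}\times\partial B''$. Then so does $Z_\nu$ for large $\nu$, and $Z_\nu\cap(B'\times B'')\to B'$ is proper and onto. Hence a uniform $c$ exists. ∎

**Lemma 3.4.** *Let $\mathcal S$ be a family of dimension $j$, let $\mathcal P\ni1$ be a finite set of nonzero polynomials, and let $O\Subset\mathbb B\times\mathbb C^N$ be open. There is $\Delta\ne0$ such that for $b$ and $v$ as in Proposition 3.1, with $d=\min(1,\operatorname{dist}(\cdot,S))$, there are smooth functions $a,\lambda$ on $O-S$ for which*

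$$|\bar\partial a|\lesssim1,\qquad|\bar\partial\lambda|\lesssim1/d,\qquad(y,z,d;a,\lambda)\text{ is tame for }\mathcal P .$$

*Proof.* We use induction on $j$. If $j=-1$, take $a=\lambda=0$. By (T1) and (T2), it suffices that $db(v)$ be tame for the coefficients of the members of $\mathcal P$. For suitable $\Delta$ this follows from Landau's theorem. Now let $j\ge0$.

*Step 1: a smaller family.* Choose $\Pi$ for the fibers of $\mathcal S$, with each $\pi$ finite on the generic fiber. For $\pi\in\Pi$, write $z=(x,w)$ with $x=\pi z$. Let $w=g_\alpha(b,x)$ be the branches of $\mathcal S$. Form the list consisting of $1$ and the nonzero functions among

- the components of $g_\alpha-g_\beta$ and of $\partial_xg_\alpha$;
- the functions $\partial^\gamma P(b,x,g_\alpha,0)$ with $P\in\mathcal P$.

Let $s_i(b,x)$ run through the quotients of two members of this list, and all roots of these quotients of order at most $\max\deg\mathcal P$.

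Choose a polynomial $h_\pi(b,x)\ne0$ off whose zeros the $g_\alpha$ and $s_i$ are holomorphic, $\mathcal S$ is the union of the graphs of the $g_\alpha$, and no nonzero coefficient of the minimal polynomial of an $s_i$ vanishes. If $h_\pi(b,\cdot)$ has no zeros on a ball of radius $r$, then on the half-size ball

$$|\partial_x\log s_i|\lesssim1/r.\tag{3.5}$$

Indeed, on an intermediate ball those coefficients vary by bounded factors. The modulus of a root is comparable to a fractional power of a ratio of two coefficients. By connectedness, the pluriharmonic function $\log|s_i|$ has bounded oscillation.

Let $\mathcal S'$ be the union of the dominant components of $\mathcal S\cap\{\prod_\pi h_\pi=0\}$. It is a family of dimension $j-1$, possibly empty. Let $\mathcal F_\pi$ consist of $\rho$, the $s_i$ and the components of the $w-g_\alpha$. Apply the induction hypothesis to $\mathcal S'$ on a neighborhood of $\overline O$, after adding to $\mathcal P$ the coordinates of $z$, the function $\rho$, the $h_\pi$ and the sets $\mathcal F_\pi'$. We obtain $a',\lambda',d'$. Tameness for the coordinates and for $\rho$ gives

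$$|a'|\lesssim1,\qquad|\lambda'|\lesssim\langle d'\rangle.\tag{3.6}$$

Enlarge the zero set of $\Delta$ so that it contains the images of the discarded components, and so that off it the fibers of $\mathcal S$ and $\mathcal S'$ have the expected pure dimension.

*Step 2: the branches near a point.* Let $p=(y_0,x_0,w_0)\in S-S'$ be close to $O$, and put $r=d'(p)$. Below, $c>0$ is a uniform constant that may decrease. Choose $\pi$ by Lemma 3.3 for the fiber over $y_0$. Then $h=h_\pi$ has no zeros on $\{y_0\}\times B(x_0,cr)$, and after decreasing $c$ we have $|h|\approx\|h\|$ there.

Tameness and (3.6) give $\|\partial_vh-\kappa_hh\|\lesssim\|h\|/r$ for $|y-y_0|<cr$. This holds for every $v$. So $h(y,x)/h(y,x_0)$ has $y$-derivative $O(1/r)$ as long as it stays bounded. It follows that $h$ has no zeros on $U=\{|y-y_0|<cr,\ |x-x_0|<cr\}$, and we may assume that (3.5) holds there.

At a point with $(y,x)\in U$ and $|w-w_0|<cr$, write $a'=(\xi,a'_w)$ and put

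$$\lambda_i=(\partial_v+\xi\cdot\partial_x)\log s_i,\qquad\eta_\alpha=(\partial_v+\xi\cdot\partial_x)g_\alpha .$$

By (T3), (3.5) and the maximum principle on the disk bounded by $C$,

$$|\lambda_i-\lambda_l|\lesssim\langle s_i/s_l\rangle,\qquad|\lambda_i-\lambda'|\lesssim\langle s_i/r\rangle.\tag{3.7}$$

Take $s_l=1$ and let $v$ vary. This gives the bound

$$|\nabla\log s_i|\lesssim r^{-1}+\langle s_i\rangle\quad\text{on }U.\tag{3.8}$$

By Gronwall's inequality, a bound $|s_i|\lesssim1$ or $|s_i|\lesssim r$ at one point of $U$ holds on all of $U$.

Let $g_0$ be the branch through $p$. Lemma 3.3 and Cauchy's estimate bound $\partial_xg_0$ at $(y_0,x_0)$, hence on $U$. Wherever $|g_0-w_0|\le r$, apply (T3) to the components of $(w-g_0)/\rho$ and use the maximum principle. For $\alpha=0$ we get

$$|a'_w-\eta_\alpha-\lambda'(w-g_\alpha)|\lesssim r.\tag{3.9}$$

In particular $|\partial_vg_0|\lesssim1$ there. After decreasing $c$, continuity gives $|g_0-w_0|\le r$ on $U$.

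Call $g_\alpha$ *near* if $|g_\alpha-g_0|\le3r$ somewhere on $U$. By (3.7) and (3.8), a near branch satisfies $|g_\alpha-g_0|\lesssim r$, $|\nabla g_\alpha|\lesssim1$ and (3.9) throughout.

*Step 3: the local field.* Let $\alpha$ run over the near branches. On $B(p,cr)-S$ put

$$\sigma_\alpha=|w-g_\alpha|,\qquad\sigma=\Big(\sum\sigma_\alpha^{-2}\Big)^{-1/2},\qquad p_\alpha=\sigma^2/\sigma_\alpha^2 .$$

Then $\sigma\approx d$, $\sum p_\alpha=1$ and $|\nabla p_\alpha|\lesssim p_\alpha/\sigma$.

Add the pair $(r,\lambda')$ to the pairs $(s_i,\lambda_i)$. Put $t_i=\log|s_i/\sigma|$. Let $q_i$ be proportional to $(1+t_i^2)^{-1}$, with $\sum q_i=1$, and put $\hat\lambda=\sum q_i\lambda_i$. Since $\sum q_i|t_i|\lesssim1+\min|t_i|$, (3.7) gives

$$|\hat\lambda-\lambda_i|\lesssim\langle s_i/\sigma\rangle.\tag{3.10}$$

We have $|\bar\partial\lambda_i|\lesssim1/r$, by (3.5) and the induction hypothesis. With (3.8) and (3.10), this yields

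$$|\bar\partial\hat\lambda|\lesssim r^{-1}+\sum q_i|\nabla t_i|\lesssim1/\sigma .$$

Now put

$$A_\alpha=\eta_\alpha+\hat\lambda(w-g_\alpha),\qquad\hat a=\Big(\xi,\ \sum p_\alpha A_\alpha\Big).$$

Let $g_\beta$ be a closest branch. Each nonzero component of $A_\alpha-A_\beta$ is $(\lambda_i-\hat\lambda)s_i$ with $|s_i|\le2\sigma_\alpha$. Hence $|A_\alpha-A_\beta|\lesssim\sigma_\alpha\langle\sigma_\alpha/\sigma\rangle$ and $\sum p_\alpha|A_\alpha-A_\beta|\lesssim\sigma$. Also $|\bar\partial A_\alpha|\lesssim\sigma_\alpha/\sigma$. It follows that $|\bar\partial\hat a|\lesssim1$. By (3.9) and (3.10),

$$|\hat a-a'|\lesssim r,\qquad|\hat\lambda-\lambda'|\lesssim r/\sigma.\tag{3.11}$$

Consider the ball with center $(x,g_\beta)$, radius $\sigma$, velocity $(\xi,\eta_\beta)$ and rate $\hat\lambda$. A quotient of two of the functions $c_\gamma$ in (T2) is an $s_i$ or a power of some $s_i/\sigma$. So this ball is tame for $\mathcal P$, by (3.7) and (3.10). By (T1), so is $(y,z,d;\hat a,\hat\lambda)$.

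*Step 4: patching.* Take a Whitney partition of unity on $O-S'$, with supports of radius a small multiple of $d'$ and gradients $O(1/d')$. On the balls close to $S$ use the pairs $(\hat a,\hat\lambda)$. On the others $d\approx d'$, and we use $(a',\lambda')$. The derivative bounds for the resulting pair follow from (3.11), and tameness follows from convexity. ∎

*Proof of Proposition 3.1.* Apply Lemma 3.4 with $f\in\mathcal P$. Each $\hat a$ extends to $S-S'$ with value $(\xi,\eta_\beta)$. There it is smooth, $(v,\hat a)$ is tangent to $S$, and $|\hat a|+|\bar\partial\hat a|\lesssim1$. The bound for $f$ is part of (3.7). By (3.11), these properties survive the patching. ∎

## 4. Cancellation

In this section we show that each almost constant, almost holomorphic tangent field gains a factor in the supertrace. This replaces Getzler's rescaling [Ge]. We then prove a variation formula, in the spirit of the anomaly formulas of [BGS].

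Consider a local model, an integer $k$, and numbers $\epsilon_1,\dots,\epsilon_M\in(0,1]$ with $\epsilon_i=1$ for $i>k$. We assume the following.

**(H1)** The $C^1$-norm of $g_{i\bar l}-\delta_{il}$ is $\lesssim\epsilon_i\epsilon_l$.

**(H2)** For $j\le k$ there is a vector field $\partial_j+a_j$ tangent to $Y$, smooth off a nowhere dense analytic subset, with $a_j$ in the span of $\partial_{k+1},\dots,\partial_M$. It satisfies $|a_j|+|\bar\partial a_j|\lesssim\epsilon_j$, and $\ell^{-1}(\partial_j+a_j)\ell$ is bounded.

Let $\mathcal L$ be the space of $L^2$-forms of type $(m,0)$ with values in $\Lambda\mathbb C^M$, the latter with its standard inner product. From now on $\mathcal V$ is also tensored with $\Lambda\mathbb C^M$. Thus $\mathcal V\subset\mathcal L\subset\mathcal V'$, where the prime denotes the antidual.

Let $\mathcal Z$ be the closure of the compactly supported elements of $\operatorname{Dom}(D)$. Let $H_0$ be the self-adjoint operator of the form $\|Du\|^2$ on $\mathcal Z$. By Lemma 2.2 there is a closed embedding $J:\mathcal Z\to\mathcal V$, and $\mathcal Z$ does not depend on $g$.

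On $\mathcal L$ and $\mathcal V$ we have $2k$ odd operators $c_\nu$, namely $\partial_j\wedge$ and $\iota(dz_j)$ for $j\le k$. We give both the weight $\epsilon_\nu=\epsilon_j$. On $\mathcal Z$ we let them act as $(\partial_j+a_j)\wedge$ and $\iota(dz_j)$; by (H2), these preserve (2.3). On antiduals, each acts as the adjoint of its partner. In all cases they satisfy the canonical anticommutation relations.

For an operator $T$ between such spaces, let $\operatorname{ad}_\nu T$ be its supercommutator with $c_\nu$. The maps $\operatorname{ad}_\nu$ anticommute. Put

$$|T|_\epsilon=\sum_{\nu_1<\dots<\nu_r}\frac{\|\operatorname{ad}_{\nu_1}\cdots\operatorname{ad}_{\nu_r}T\|}{\epsilon_{\nu_1}\cdots\epsilon_{\nu_r}},$$

including the term $r=0$. Define $|T|_{\epsilon,1}$ in the same way with the trace norm. We call $T$ *slow* if $|T|_\epsilon\lesssim1$, and *slow of trace class* if $|T|_{\epsilon,1}\lesssim n_\Omega$.

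By the Leibniz rule, products of slow operators are slow, and $|T^{-1}|_\epsilon$ is bounded by a polynomial in $|T|_\epsilon$ and $\|T^{-1}\|$. The operators $\epsilon_i\partial_i\wedge$ and $\epsilon_i\iota(dz_i)$ are slow for all $i\le M$. For both norms,

$$|\operatorname{ad}_\nu T|\le\epsilon_\nu|T|.\tag{4.1}$$

If $T$ is even and $e,\iota$ are partners, then $\operatorname{Str}T=\operatorname{Str}(\iota e\{\iota,[e,T]\})$. Applying this for each $j\le k$ gives

$$|\operatorname{Str}T|\lesssim\epsilon_1^2\cdots\epsilon_k^2\,|T|_{\epsilon,1}.\tag{4.2}$$

Let $P$ be the $g$-orthogonal projection of $\mathcal L$ onto the forms on $Y$. Put $R(s)=(H_0-s)^{-1}P$.

**Lemma 4.3.** *The operator $P$ is slow. The operator $R(s):\mathcal V'\to\mathcal V$ is slow. It is also the sum of a polynomial in $s$ with slow coefficients and an operator that is slow of trace class. The constants are polynomial in $|s|$ and $\operatorname{dist}(s,[0,\infty))^{-1}$.*

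*Proof.* An iterated supercommutator of $J$ is zero or $\pm a_{j_1}\wedge\dots\wedge a_{j_r}\wedge J$. So $J$ is slow by (H2). The Gram matrix $G=\Lambda g$ is a normally ordered polynomial in the operators $(g_{i\bar l}-\delta_{il})\partial_l\wedge\iota(dz_i)$. So $G$ is slow by (H1). By Lemma 2.2,

$$R(s)=J\big(J^\dagger(\bar\partial^\dagger G\bar\partial-sG)J\big)^{-1}J^\dagger G,$$

where $\bar\partial$ acts componentwise and so commutes with the $c_\nu$. The inverse is bounded by the spectral theorem, hence is slow. Likewise $P=J(J^\dagger GJ)^{-1}J^\dagger G$ on $L^2$ is slow. Finally, with $p=2M+2$,

$$R(s)=\sum_{i<p}(s+1)^iR(-1)^{i+1}+(s+1)^pR(-1)^pR(s).$$

The last term passes $p$ times through the inclusion $\mathcal V\to\mathcal L$. Apply Lemma 2.5(b). ∎

For a Schwartz function $\psi$, the Helffer-Sjöstrand formula gives $\psi(H_0)P=\int R(s)\,d\nu_\psi(s)$. The measure $\nu_\psi$ vanishes to any required order on the real axis and at infinity, and it annihilates polynomials. Therefore:

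**(4.4)** *The $\nu_\psi$-integral of a product of resolvents, commutators $\epsilon_\nu^{-1}\operatorname{ad}_\nu R(s)$ and slow operators independent of $s$ is slow of trace class. The bound is a Schwartz seminorm of $\psi$.*

Say that $\psi$ has *unit range* if the Fourier transform of $\psi(s^2)$ is supported in $[-1,1]$. The wave equation has finite propagation speed, since $\|[D,h]\|\lesssim\sup|dh|$. Thus for such $\psi$, the operators $\psi(H)$ and $\psi(H_0)$ agree on forms supported far enough from $\partial\Omega$, and they are determined by a bounded neighborhood of the support.

We now take $\Omega=\{|y|<\frac12\}\times\{|\zeta|<R_0\}\subset\mathbb C^N\times\mathbb C^N$. We suppose that each $\partial/\partial y_j$ has a lift to $Y$ with the bounds of Proposition 3.1. Let $\Phi$ be a smooth real function on $\overline\Omega$ that is strictly plurisubharmonic in $\zeta$. For small $\epsilon$, use the Kähler form $i\partial\bar\partial(\Phi+\epsilon^{-2}|y|^2)$.

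Let $\Psi$ be a smooth $(p,p)$-form supported in $\{|y|\le\frac18,|\zeta|\le1\}$, and let $\psi$ have unit range. We take $R_0$ large compared with the propagation distance in $\zeta$. Put

$$\mathcal T(\Phi,\epsilon)=\operatorname{Str}\big(c(\Psi)\psi(H)\big).$$

**Proposition 4.5.** *For small $\epsilon$, we have $|\partial\mathcal T/\partial\epsilon|\lesssim1$. If $F$ is smooth, and holomorphic in $\zeta$, then the derivative of $\mathcal T$ in the direction $\dot\Phi=\operatorname{Re}F$ is $O(\epsilon)$. The bounds are uniform when $\Phi,F,\Psi$ range over $C^\infty$-bounded sets and the $\zeta$-Hessian of $\Phi$ has a positive lower bound.*

*Proof.* In the coordinates $(y/\epsilon,\zeta)$, conditions (H1) and (H2) hold with $k=N$ and $\epsilon_j=\epsilon$. Also $n_\Omega\lesssim\epsilon^{-2N}$. By (4.2), an operator that is slow of trace class has bounded supertrace.

The derivative $\epsilon\,\partial/\partial\epsilon$ corresponds to $F=-2\epsilon^{-2}|y|^2$. So in both cases we must show that $\dot{\mathcal T}=O(\epsilon)$. The derivative exists by Lemma 4.3, because the forms defining $H_0$ vary smoothly on the fixed space $\mathcal Z$. Extend it complex-linearly in $\dot\Phi$. Taking adjoints exchanges $(F,\Psi)$ with $(\bar F,\pm\bar\Psi)$, so it suffices to treat $\dot\Phi=F$.

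View the states as $(m,*)$-forms, so that $Q$ is fixed. The inner product has derivative $-\langle\alpha\,\cdot,\cdot\rangle$, where

$$\alpha=\sum_ld\bar y_l\wedge\iota\big(\partial(\partial F/\partial\bar y_l)\big).$$

We treat one summand and write it as $e\iota$, with $e=d\bar y\wedge$. The operator $\iota$ anticommutes with $Q^*$. Hence

$$\dot Q^*=[\alpha,Q^*]=-B\iota,\qquad B=\{e,Q^*\}=[H,\bar y].$$

Here $B$ is the adjoint of the derivative $\bar\nabla$ along the vector dual to $dy$.

The domain of $Q^*$ varies, so we interpret this through resolvents, as in [Te]. If the new inner product is $\langle A\cdot,\cdot\rangle$, then $Q^*_A=A^{-1}Q^*A$, and the resolvents $r,r_A$ of the two Dirac operators satisfy

$$r_A-r=r_A(1-A^{-1})(Q^*r)-(r_AQ_A^*)(1-A^{-1})r .$$

All factors are bounded. For $R=(H-s)^{-1}$ this gives the weak derivative $\dot R=\{Q,RB\iota R\}$. Now $RB\iota R=[\bar y,R]\iota+RB[\iota,R]$. So with $K=\psi(H)$,

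$$\dot K=\{Q,S\},\qquad S=[\bar y,K]\iota+E,\qquad E=\int RB[\iota,R]\,d\nu_\psi .$$

By Duhamel's formula, $S=\int RB\iota R\,d\nu_\psi$ is a superposition of the operators

$$H^{-1/2}\sin\big((\sigma-\sigma')\sqrt H\big)\,B\iota\,\cos(\sigma'\sqrt H),\qquad0\le\sigma'\le\sigma\le1 .$$

Thus $S$ has finite propagation, and near the support of $\Psi$ we may compute $K,S,E$ with $H_0$. There they are trace class from $\mathcal V'$ to $\mathcal V$, by (4.4). This justifies the cyclic permutations that follow.

Put $C=c(\Psi)$. It is a sum of terms $\beta\wedge\iota_J$, where $\beta$ is a $(0,p)$-form and $\iota_J$ is a product of contractions. The derivative of such a term is $\beta\wedge[\alpha,\iota_J]$, so $\dot C=-[C,e]\iota$. Next, $\operatorname{Str}(C\{Q,S\})=\operatorname{Str}([C,Q]S)$. Since $[[C,Q],\bar y]=[C,e]$, we have

$$\operatorname{Str}([C,Q][\bar y,K]\iota)=-\operatorname{Str}(\iota[C,e]K).$$

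Altogether,

$$\dot{\mathcal T}=-\operatorname{Str}\big(\{\iota,[C,e]\}K\big)+\operatorname{Str}\big([C,Q]E\big).\tag{4.6}$$

We estimate the factors in (4.6), extending operators to $\mathcal L$ by means of $P$.

- Contraction with $dy_i$ or $d\zeta_i$, and exterior multiplication by their conjugates, are slow by (H1) and Lemma 4.3.
- The anticommutator of $Q$ with one of these contractions is a componentwise $\bar\partial$-derivative. So $[C,Q]$ is given by a slow operator $\mathcal V\to\mathcal L$.
- Since $|dy|\lesssim\epsilon$, the operators $\epsilon^{-1}[C,e]$ and $\epsilon^{-1}B:\mathcal L\to\mathcal V'$ are slow.
- Supercommutation with $\iota$ preserves slowness. If $F$ is bounded, $\iota$ is itself slow. If $F=-2\epsilon^{-2}|y|^2$ then $\iota=-2\epsilon^{-1}c_\nu$ for some $\nu$, and (4.1) applies.

By (4.4) and (4.2), both terms of (4.6) are $O(\epsilon)$. ∎

## 5. Degeneration

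In this section we show that supertraces at a fixed time converge along a one-parameter degeneration. For functions, a related continuity theorem is due to Yoshikawa [Yo]. We will not need to identify the limit.

**Proposition 5.1.** *Let $Y_\tau\subset\mathbb P^M$, $0<\tau<\tau_0$, be a semialgebraic family of projective varieties of pure dimension $m$ and bounded degree. Let $A_\tau\subset Y_\tau$ be a semialgebraic family of subsets. Suppose that Kähler metrics $g_\tau$ on $\mathbb P^M$ converge smoothly to a Kähler metric, and that forms $\Psi_\tau$ converge smoothly. Then for a Schwartz function $\psi$, $\operatorname{Str}(1_{A_\tau}c(\Psi_\tau)\psi(H_\tau))$ has a limit as $\tau\to0$.*

*Proof.* We use the theorem of Comte-Lion-Rolin [CLR] in the following form. For a semialgebraic family of nonnegative functions on semialgebraic sets, the set of parameters where the integral is finite, and the integral on that set, are definable in $\mathbb R_{an,exp}$. This structure is o-minimal [DMM], so a bounded definable function of $\tau$ has a limit.

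*Step 1: test families.* For each standard affine chart and each $k$, (2.4) and Gram-Schmidt give a definable orthonormal basis of $\mathcal A_k(Y_\tau)$ for small $\tau$. A *test family* is a finite sum of families $\beta\wedge u_\tau$, where $u_\tau$ is a basis element and $\beta$ is a fixed smooth $(0,*)$-form with compact support in the chart.

For test families $e$ and $e'$, both $\langle e_\tau,e'_\tau\rangle$ and $\langle1_{A_\tau}c(\Psi_\tau)e_\tau,e'_\tau\rangle$ converge. Indeed, they are sums of integrals of $u_\tau\wedge\bar u'_\tau$ against uniformly convergent continuous functions of the point and the tangent plane. Such functions can be uniformly approximated by semialgebraic ones.

Let $E$ be the Hilbert space obtained from the test families with the limiting inner product. Let $\Gamma\subset E\oplus E$ be the closure of the set of pairs $(e,Qe)$. It suffices to show that the limit of the supertrace along any ultrafilter converging to $0$ is determined by $\Gamma$ and the two limiting sesquilinear forms.

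*Step 2: the ultralimit.* Let $\mathcal H\supset E$ be the Hilbert ultraproduct of the spaces of $L^2$-forms. Let $\hat\Gamma\supset\Gamma$ be the ultraproduct of the graphs of $Q$. Let $L$ be the closure of the set of elements represented by families with bounded spectral support. Let $\mathcal N$ consist of the elements of $L^\perp$ represented by exact forms. The spectral and Hodge decompositions give

$$\hat\Gamma=\Gamma_L\oplus(\mathcal N\oplus\mathcal N),$$

where $\Gamma_L$ is the graph of a closed operator $Q_L$ on $L$. By the uniform eigenvalue bounds of Section 2, the ultralimit of the supertrace is the corresponding supertrace for the Laplacian of $Q_L$.

Suppose that $u_\tau$ is any $L^2$-bounded family of holomorphic forms on a fixed open set, and that $\beta$ is smooth with compact support in that set. Lemma 2.5(a) and a partition of unity give

$$(\beta\wedge u,\ \bar\partial\beta\wedge u)\in\Gamma.\tag{5.2}$$

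By Lemma 2.2, the components of a form of bounded energy are within $O(\delta)$ of holomorphic forms on $\delta$-balls. Hence $L\subset E$. We claim that

$$\Gamma=\Gamma_L\oplus\big((\mathcal N\cap E)\oplus(\mathcal N\cap E)\big).\tag{5.3}$$

This will finish the proof, because then $\mathcal N\cap E=\{n:(0,n)\in\Gamma\}$, so $\Gamma$ determines $\Gamma_L$ and $L$. The inclusion $\subset$ in (5.3) follows from $L\subset E$.

*Step 3: the other inclusion.* We use the operators in (2.6). Let $n\in\mathcal N\cap E$, and let $e$ be a test family. Since $(0,n)\in\hat\Gamma$ and $QW_\delta$ is bounded for fixed $\delta$, we have $W_\delta n=0$.

In the double complex we can write

$$e=u+\mathbf dk_1+k_2,\qquad\|k_1\|+\|k_2\|\le C_e\delta,$$

where $u$ is a holomorphic cochain and the entries of $k_1$ are sums of smooth forms times holomorphic forms. To see this, apply the Poincaré lemma in $\bar z$, centered in each intersection, to a constant form $d\bar z^I$. It gives $d\bar z^I=u^0+\mathbf dk^0$, where $u^0$ has constant entries of size $O(\delta^{|I|})$ and the entries of $k^0$ in Čech degree $p$ are $O(\delta^{p+1})$. Multiply by the smooth coefficient and the holomorphic form occurring in $e$. Then freeze the coefficient in the first term.

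Applying $\mathbf r(1-\mathbf p)$ gives

$$e-W_\delta e=Q\,\mathbf r(1-\mathbf p)k_1+O(C_e\delta).$$

By (5.2), $(0,e-W_\delta e)$ is within $O(C_e\delta)$ of $\Gamma$. Also $\|W_\delta e\|\lesssim\|e-n\|$. Let $\delta\to0$ and then $e\to n$. We get $(0,n)\in\Gamma$, and then $(n,0)\in\Gamma$ because $Q^2=0$.

Finally, let $(w,w')\in\Gamma_L$. By (5.2), $(W_\delta w,W_\delta w')\in\Gamma$. By (2.6), the weak limit points of $w-W_\delta w$ and $w'-W_\delta w'$ as $\delta\to0$ lie in $\mathcal N$. They also lie in $E$. As $\Gamma$ is weakly closed, $(w,w')\in\Gamma$. This proves (5.3). ∎

## 6. The limiting current

In this section we combine the preceding results. The parameter space is that of the rescaled translates of $X$, and we use it much as in MacPherson's graph construction [BFM].

Let $H$ and $c$ now refer to $(n,*)$-forms on $(X,\omega)$. For an ambient $(p,p)$-form $\gamma$, put

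$$T_t^\psi(\gamma)=t^p\operatorname{Str}\big(c(\gamma)\psi(tH)\big).$$

This is $\operatorname{Str}(c(\gamma)\psi(H))$ computed for the metric $\omega/t$. We let $T_t^\psi$ vanish on forms of other types.

**Proposition 6.1.** *For a Schwartz function $\psi$, the currents $T_t^\psi$, $0<t\le1$, have bounded mass and converge as $t\to0$. The mass measure of the limit is absolutely continuous with respect to the sum of the volume measures of finitely many subvarieties of $X$.*

*Proof.* Until the last step, $\psi$ has unit range and $\tau=\sqrt t$ is small. We may assume that $\gamma$ is supported in a small ball of an affine chart, near which $\omega=i\partial\bar\partial\varphi$.

Choose a polynomial $f$ that vanishes on $X_{sing}$ but on no component of $X$ in the chart. Apply Proposition 3.1 to the function $f(x+\tau\zeta)$ and the family

$$\{((x,\tau),\zeta):x+\tau\zeta\in X\}\subset\mathbb C^{N+1}\times\mathbb C^N .$$

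We obtain $\Delta(x,\tau)$, which we take to be divisible by $\tau$.

*Step 1: the mass of a ball.* Let $x:\mathbb B\to\mathbb C^N$, with $\mathbb B\subset\mathbb C^N$, be a holomorphic immersion into a fixed bounded set, such that $\Delta(x(y),\tau)$ never vanishes. We claim that

$$\|T_t^\psi\|\big(B(x(0),\tau)\big)\lesssim\tau^{2N}|\det x'(0)|^{-2}.\tag{6.2}$$

Choose bases, orthonormal for the Euclidean metric and for $\omega$ at $x(0)$, in which $x'(0)$ is diagonal with entries $0<b_j\lesssim1$. At $y=0$, Proposition 3.1 gives vector fields $\partial_j+(\tau/b_j)a_j$ tangent to $(X-x(0))/\tau$. Order them so that $\tau/b_j$ is less than a small fixed constant exactly for $j\le k$. For these $j$ put $\epsilon_j=\tau/b_j$. Then $\epsilon_j\gtrsim\tau$.

Pass to Kähler normal coordinates by a quadratic map $\zeta\mapsto\zeta+O(\tau)$. The metric $\omega/t$ becomes $1+O(\tau^2)$ in $C^1$, so (H1) holds. The first $k$ fields remain of the form $\partial_j+O(\epsilon_j)$, with $\bar\partial$-derivative $O(\epsilon_j)$. Multiplying them by the inverse of the matrix of their first $k$ components gives (H2).

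In these coordinates the coefficients of $\gamma$ are $O(\tau^{2p}\sup|\gamma|)$. So $c(\gamma)$ is slow when $\sup|\gamma|\le1$. Now (6.2) follows from (4.2), (4.4) and finite propagation.

*Step 2: domination.* Fix $\chi\ge0$, smooth and supported in the unit ball, with integral one. Then

$$T_t^\psi(\gamma)=\int_{\mathbb C^N}\varrho_\tau(x)\,dx,\qquad\varrho_\tau(x)=\tau^{-2N}\,T_t^\psi\Big(\chi\big(\tfrac{\cdot-x}{\tau}\big)\gamma\Big).$$

Take an embedded resolution of $\{\Delta=0\}\subset\mathbb C^{N+1}$. The relevant compact part of $\{\tau=0\}$ is covered by finitely many polydisks $\{|w_i|<\frac12\}$ with the following properties. The coordinates $w_0,\dots,w_N$ are algebraic functions. On the unit polydisk, $\Delta$ is a monomial times a unit, and $\tau=\mathrm{const}\cdot\prod w_i^{m_i}$.

Use a partition of unity. Split the level set of $\tau$ according to which $|w_i|$ with $m_i>0$ is smallest; say it is $|w_0|$. There $w'=(w_1,\dots,w_N)$ gives local coordinates, with at most $m_0$ sheets. For a small fixed $c$, the map

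$$y\longmapsto\big(w_i\exp(c\,y_i\log|w_i|)\big)_{i\ge1}$$

lifts to a map from $\mathbb B$ to the level set. The lift stays in the unit polydisk and avoids $\{\Delta=0\}$. Therefore (6.2) gives

$$|\varrho_\tau(x)|\,\Big|\det\frac{\partial x}{\partial w'}\Big|^2\lesssim\Big(\sup_{B(x,\tau)}|\gamma|\Big)\prod_{i=1}^N\frac1{|w_i|^2\log^2|w_i|}.\tag{6.3}$$

The product is integrable and independent of $\tau$. This bounds the mass.

It also shows that any limit is dominated by pushforwards of integrable densities on the components of $\{\tau=0\}$. Each component maps dominantly to a subvariety of $\mathbb C^N$, so its pushforward is absolutely continuous with respect to the volume of that subvariety. Since the limit is supported on $X$, only subvarieties of $X$ contribute.

*Step 3: convergence.* By (6.3), we may discard a small neighborhood of $\{w_1\cdots w_N=0\}$. On what remains, $|w_0|$ is smallest once $\tau$ is small. Choose a sheet over a small ball in the variables $w'$, and rescale the ball to $\mathbb B$. Then $x=x_\tau(y)$ is an algebraic function of $(y,\tau^{1/m_0})$, holomorphic up to $\tau=0$. It suffices to prove the convergence of

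$$I(\tau)=\int\theta(y)\,\varrho_\tau(x_\tau(y))\,|\det x_\tau'(y)|^2\,dy,$$

for $\theta$ smooth and supported in $\{|y|<\frac18\}$.

Put $z=x_\tau(y)+\tau\zeta$. We apply Proposition 4.5 to $Y_\tau=\{(y,\zeta)\in\Omega:z\in X\}$, with

$$\Phi_\tau=\tau^{-2}\big(\varphi(z)-\varphi(x_\tau)-2\tau\operatorname{Re}\,\partial\varphi(x_\tau)\zeta\big),\qquad\Psi_\tau=\theta(y)\chi(\zeta)\,\mathrm{vol}_\zeta\wedge z^*\gamma,$$

and with the unit range function $\tilde\psi=(-1)^N\psi^{(N)}$. Both $\Phi_\tau$ and $\Psi_\tau$ converge smoothly as $\tau\to0$. Since $x_\tau$ is algebraic, $Y_\tau$ is a semialgebraic union of local components of an algebraic family $Z_\tau$ of bounded degree. Proposition 3.1 provides the lifts, uniformly in $\tau$.

First fix $\tau$, and replace $\Phi_\tau$ by $\tau^{-2}\varphi(z)$. The difference is the real part of a function holomorphic in $\zeta$. By the second part of Proposition 4.5, applied along the segment between the two potentials, $\mathcal T$ changes by $O_\tau(\epsilon)$.

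In the coordinates $(z,y)$, the new metric is the product of $\omega/t$ with a flat metric on $\mathbb C^N$. By finite propagation we can compute on $X\times\mathbb C^N$. The supertrace over the flat factor selects the term of $\Psi_\tau$ that contains all the $dy_j$ and $d\bar y_j$. So it replaces $\mathrm{vol}_\zeta$ by $\tau^{-2N}|\det x_\tau'|^2\mathrm{vol}_y$. The factor $\epsilon^{2N}$ from $c(\mathrm{vol}_y)$ cancels the factor $\epsilon^{-2N}$ from the volume. Also

$$\int_{\mathbb C^N}\tilde\psi(s+|\xi|^2)\,d\xi=\pi^N\psi(s).$$

Thus the supertrace for the product metric is $C_NI(\tau)$, where $C_N\ne0$ depends only on $N$.

Hence $\lim_{\epsilon\to0}\mathcal T(\Phi_\tau,\epsilon)=C_NI(\tau)$. The first part of Proposition 4.5 now gives

$$|\mathcal T(\Phi_\tau,\epsilon)-C_NI(\tau)|\lesssim\epsilon,\quad\text{uniformly in }\tau.\tag{6.4}$$

Next fix $\epsilon$. The region on which $\mathcal T(\Phi_\tau,\epsilon)$ depends lies in the interior of an ellipsoid contained in $\Omega$. Extend the metrics from that region to Kähler metrics on $\mathbb P^{2N}$, by taking a regularized maximum with a large multiple of a suitable Fubini-Study potential. Apply Proposition 5.1 to the closures of the $Z_\tau$, with $A_\tau=Y_\tau$. It shows that $\mathcal T(\Phi_\tau,\epsilon)$ converges as $\tau\to0$. By (6.4), so does $I(\tau)$.

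*Step 4: general $\psi$.* A dyadic decomposition of the Fourier transform of $\psi(s^2)$ gives $\psi=\sum_{l\ge0}\psi_l(4^l\,\cdot)$ on $[0,\infty)$. Here the $\psi_l$ have unit range, and their Schwartz seminorms decay faster than any power of $2^{-l}$. On $(p,p)$-forms,

$$T_t^\psi=\sum_l4^{-lp}\,T^{\psi_l}_{4^lt}.$$

If $4^lt$ is small, Step 2 bounds the mass of the $l$th term by a seminorm of $\psi_l$. Otherwise the eigenvalue bounds of Section 2 do so. The proposition follows by dominated convergence. ∎

For $\psi(s)=e^{-s}$ on $[0,\infty)$, define a current $T$ on $(p,p)$-forms by

$$T=(2\pi i)^p\lim_{t\to0}T_t^\psi .$$

By Step 4 and finite propagation, $T$ is locally determined by $(X,\omega)$.

## 7. Todd class

In this section we couple the operator to a vector bundle and compute its index. We then prove Theorems 1.2 and 1.3.

Let $V$ be a smooth Hermitian bundle on a neighborhood of $X$, with a unitary connection of curvature $\Theta$. Let $D_V$ be the twisted operator on $(n,*)$-forms. Locally it is a bounded perturbation of a sum of copies of $D$.

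**Proposition 7.1.** *The supertrace measures of $e^{-tD_V^2}$ have bounded total variation for $0<t\le1$, and $\lim_{t\to0}\operatorname{Str}(fe^{-tD_V^2})=T(f\operatorname{ch}(V))$ for $f\in C(X)$.*

*Proof.* Work in the local model used for (6.2), in a unitary frame whose connection form $A$ vanishes at the center. Then $A=O(\tau^2)$. Also $\Theta=\Theta_0+O(\tau^3)$, where $\Theta_0=O(\tau^2)$ is constant. The Bochner-Kodaira formula is

$$\|D_Vu\|^2=\|\bar\nabla u+A^{0,1}\otimes u\|^2+\langle c(\Theta)u,u\rangle .$$

It holds on all of $\mathcal Z$. Indeed, for real $h$, Lemma 2.2 shows that $\langle D(hu),Dv\rangle-\langle Du,D(hv)\rangle$ equals the same expression with $\bar\nabla$. Writing $A=\sum A_i\,dh_i$, we see that the two sides differ by a bounded pointwise term. That term vanishes by the formula on $X_{reg}$.

Thus the form of $D_V^2$ is that of $H_0+\mathcal R_0+\tau\mathcal R_1$. Here $\mathcal R_1:\mathcal V\to\mathcal V'$ is slow, and $\mathcal R_0$ is the quadratic expression in the operators $\tau\partial_i\wedge$ and $\tau\iota(d\zeta_i)$ given by $\Theta_0$. The proof of Lemma 4.3 applies to the resolvent $R_V(s)$ of this form.

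By (4.1), the operators $\tau\partial_i\wedge$ and $\tau\iota(d\zeta_i)$ supercommute with every slow operator, including each other, up to $\tau$ times a slow operator. Up to such errors, $\mathcal R_0^{N+1}$ therefore vanishes, and the resolvent identity gives $R_V=\sum_{p\le N}(-\mathcal R_0)^pR^{p+1}$.

Integrate against $\nu_\psi$, for $\psi$ of unit range. By (4.4) and (4.2), the measure

$$f\longmapsto\operatorname{Str}\big(f\psi(tD_V^2)\big)-\sum_p\frac1{p!}T_t^{\psi^{(p)}}\big(f\operatorname{tr}\Theta^p\big)$$

satisfies (6.2) with an extra factor of $\tau$. By Step 2 of Proposition 6.1, its total variation is $O(\tau)$. By Step 4, its total variation is bounded and tends to zero for every Schwartz function $\psi$. Take $\psi(s)=e^{-s}$, and note that $\operatorname{tr}(-\Theta)^p/p!=(2\pi i)^p\operatorname{ch}_p(V)$. ∎

The proof is local. So it also applies to a Hermitian holomorphic bundle on $X$, which extends locally to the ambient space.

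The pushforward of the Todd class does not depend on the resolution [BFM]. We take $\pi:\widetilde X\to X$ to be a composition of blowups. Then there is a section $\sigma$ of a Hermitian line bundle, vanishing on the exceptional set, such that $|\sigma|\le1$ and $\tilde\omega=C\pi^*\omega+i\partial\bar\partial\log|\sigma|^2$ extends to a Kähler form on $\widetilde X$.

**Proposition 7.2.** *The index of $D_V$ is $\int_{\widetilde X}\operatorname{Td}(T\widetilde X)\operatorname{ch}(K_{\widetilde X})\,\pi^*\operatorname{ch}(V)$.*

*Proof.* As in [Be2], we degenerate a metric on the resolution. Let $D_\eta$ be the operator for $\omega_\eta=\pi^*\omega+\eta\tilde\omega$. Forms supported away from a divisor are a core for it, so Lemma 2.1 applies. Let $w_\eta$ be unit vectors with bounded spectral support, converging locally to $w\in\operatorname{Dom}(D)$. We claim that $\|w\|=1$.

Elliptic estimates bound $w_\eta$ and $Qw_\eta$ pointwise by a power of $1/\eta$. The weight $|\sigma|^{-2\sqrt\eta}$ is at most $e^2$ where $|\sigma|\ge e^{-1/\sqrt\eta}$, and its integral over the remaining set is $O(e^{-c/\sqrt\eta})$. Hence $w_\eta$ and $Qw_\eta$ are bounded in the weighted norm.

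On the preimage of a ball $B(x,\delta)$, and for $\eta\le\delta^4$, the function $\sqrt\eta\log|\sigma|^2+C\delta^{-2}|z-x|^2$ has complex Hessian at least $\delta^{-2}\omega_\eta$. So (2.6) holds in the weighted norms, for the cover pulled back from $X$. Pairing it with $w_\eta$ in the unweighted inner product gives

$$1=\langle W_\delta w_\eta,w_\eta\rangle_\eta+O(\delta).$$

For fixed $\delta$, the form $W_\delta w_\eta$ comes from a bounded holomorphic cochain. By Montel's theorem, a subsequence converges to some $w'$ in $L^2$ for $\omega$. Thus $1=\langle w',w\rangle+O(\delta)$. Taking local weak limits in (2.6) gives $w=w'+Qk'+k''$, with $\|k'\|+\|k''\|\lesssim\delta$. As $w\in\operatorname{Dom}(Q^*)$, we get $\|w\|^2=1+O(\delta)$. This proves the claim.

Consequently, any family bounded in graph norm has a subsequence that converges without loss of norm. By a partition of unity, the same holds with coefficients in $V$. So orthonormal eigenforms of $D_{V,\eta}^2$ with bounded eigenvalues subconverge to orthonormal eigenforms of $D_V^2$. These limits span a dense subspace, because $(D_{V,\eta}+i)^{-1}v\to(D_V+i)^{-1}v$ for smooth $v$ supported away from the exceptional set.

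Hence the even and odd eigenvalues converge with multiplicity, and $D_V$ and $D_{V,\eta}$ have the same index. The Atiyah-Singer theorem on $\widetilde X$ finishes the proof. ∎

We now prove Theorems 1.2 and 1.3. By the McKean-Singer formula and Propositions 7.1 and 7.2,

$$T(\operatorname{ch}(V))=\int_{\widetilde X}\operatorname{Td}(T\widetilde X)\operatorname{ch}(K_{\widetilde X})\,\pi^*\operatorname{ch}(V)\tag{7.3}$$

for every smooth $V$ with a unitary connection. Apply this to the trivial line bundle with connection $d+i\sum s_j\beta_j$, where the $\beta_j$ are real $1$-forms. The coefficient of $s_1\cdots s_p$ gives $T(d\beta_1\wedge\dots\wedge d\beta_p)=0$. Such products span the exact $2p$-forms, so $T$ is closed. Chern characters span the even cohomology of a neighborhood that deformation retracts to $X$, so (7.3) determines the homology class of $T$.

On $(p,p)$-forms, define

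$$\mathbf{Td}(X)=(-1)^{n-p}\,T .$$

The component of $\operatorname{Td}(T\widetilde X)\operatorname{ch}(K_{\widetilde X})$ of degree $2j$ is $(-1)^j\operatorname{Td}_j(T\widetilde X)$. This gives the first statement of Theorem 1.3. If the singularities are rational then $R\pi_*\mathcal O_{\widetilde X}=\mathcal O_X$, and the second statement follows from [BFM].

The conjugate-linear Hodge star takes $V$-valued $(0,q)$-forms to $V^*$-valued $(n,n-q)$-forms, and it carries $\triangle_V$ to $D_{V^*}^2$. Since $\operatorname{ch}_p(V^*)=(-1)^p\operatorname{ch}_p(V)$, Proposition 7.1 gives part (1) of Theorem 1.2.

We have already seen that $T$ is locally determined. On $X_{reg}$, compare Proposition 7.1 with the classical local index theorem [Pat, Ge], for all unitary connections. The forms $\operatorname{ch}(V)$ span the even forms at each point, so $\mathbf{Td}(X)$ is the Todd form there. This proves part (2).

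Finally, by Proposition 6.1 there are finitely many disjoint smooth locally closed subvarieties $S$, one of which is $X_{reg}$, such that $T=\sum1_ST$ and each $1_ST$ has an integrable density on $S$. A closed current of order zero is normal, so each $1_ST$ is flat. A flat current carried by a submanifold is a current on that submanifold [Fe, 4.1.15 and 4.1.17]. Hence $1_ST$ is given by an integrable form on $S$. This proves part (3). ∎

**Remark 7.4.** The forms $\beta_S$ are obtained as limits, and we have not found a closed formula for them. For wedge metrics, the corresponding terms involve the Bismut-Cheeger forms of the links [AG]. The proof also gives no rate of convergence. We used that $X$ is algebraic in Lemma 2.5 and in Sections 3 and 5, so the case of a general compact Kähler space is not covered.

## References

[AG] P. Albin and J. Gell-Redman, *The index formula for families of Dirac type operators on pseudomanifolds*, arXiv:1712.08513.

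[BFM] P. Baum, W. Fulton and R. MacPherson, *Riemann-Roch for singular varieties*, Publ. Math. IHÉS 45 (1975).

[Be1] F. Bei, *On the Laplace-Beltrami operator on compact complex spaces*, arXiv:1706.05962.

[Be2] F. Bei, *Compact convergence, deformation of the $L^2$-$\bar\partial$-complex and canonical K-homology classes*, arXiv:2308.12667.

[BP] F. Bei and P. Piazza, *On analytic Todd classes of singular varieties*, arXiv:1904.06917.

[BR] L. Bers and H. Royden, *Holomorphic families of injections*, Acta Math. 157 (1986).

[BGS] J.-M. Bismut, H. Gillet and C. Soulé, *Analytic torsion and holomorphic determinant bundles I-III*, Comm. Math. Phys. 115 (1988).

[BL] J. Brüning and M. Lesch, *On the spectral geometry of algebraic curves*, J. Reine Angew. Math. 474 (1996).

[Ch] J. Cheeger, *Spectral geometry of singular Riemannian spaces*, J. Differential Geom. 18 (1983).

[CLR] G. Comte, J.-M. Lion and J.-P. Rolin, *Nature log-analytique du volume des sous-analytiques*, Illinois J. Math. 44 (2000).

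[De] J.-P. Demailly, *Estimations $L^2$ pour l'opérateur $\bar\partial$ d'un fibré vectoriel holomorphe semi-positif au-dessus d'une variété kählérienne complète*, Ann. Sci. École Norm. Sup. 15 (1982).

[DMM] L. van den Dries, A. Macintyre and D. Marker, *The elementary theory of restricted analytic fields with exponentiation*, Ann. of Math. 140 (1994).

[Fe] H. Federer, *Geometric Measure Theory*, Springer (1969).

[Ge] E. Getzler, *A short proof of the local Atiyah-Singer index theorem*, Topology 25 (1986).

[LW] R. Lärkäng and E. Wulcan, *Chern currents of coherent sheaves*, arXiv:2105.14843.

[Lo] J. Lott, *A Dolbeault-Hilbert complex for a variety with isolated singular points*, Ann. K-Theory 4 (2019).

[Mo] T. Mostowski, *Lipschitz equisingularity*, Dissertationes Math. 243 (1985).

[OR] N. Øvrelid and J. Ruppenthal, *$L^2$-properties of the $\bar\partial$ and the $\bar\partial$-Neumann operator on spaces with isolated singularities*, arXiv:1212.1777.

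[PS] W. Pardon and M. Stern, *$L^2$-$\bar\partial$-cohomology of complex projective varieties*, J. Amer. Math. Soc. 4 (1991).

[Par] A. Parusiński, *Lipschitz stratification of subanalytic sets*, Ann. Sci. École Norm. Sup. 27 (1994).

[Pat] V. K. Patodi, *An analytic proof of Riemann-Roch-Hirzebruch theorem for Kaehler manifolds*, J. Differential Geom. 5 (1971).

[Sin] I. M. Singer, *Future extensions of index theory and elliptic operators*, in Prospects in Mathematics, Ann. of Math. Studies 70 (1971).

[Siu] Y.-T. Siu, *Complex-analyticity of harmonic maps, vanishing and Lefschetz theorems*, J. Differential Geom. 17 (1982).

[Te] N. Teleman, *The index of signature operators on Lipschitz manifolds*, Publ. Math. IHÉS 58 (1983).

[Yo] K.-I. Yoshikawa, *Degeneration of algebraic manifolds and the spectrum of Laplacian*, Nagoya Math. J. 146 (1997).
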